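\documentclass[11pt, letterpaper]{amsart}
\usepackage{amsmath,amssymb,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\RR}{\mathbb{R}}
\renewcommand{\SS}{\mathbb{S}}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cG}{\mathcal G}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\reg}{reg}
\DeclareMathOperator{\sing}{sing}
\DeclareMathOperator{\tr}{tr}

\title[Flows on one side of a shrinker]{Mean curvature flow on one side of a shrinker with bounded curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

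\begin{abstract}
We classify the ancient mean curvature flows that emerge to one side of a self-shrinker with bounded curvature, in every dimension and with no hypothesis on the ends of the shrinker. Each side is swept out by the parabolic dilations of a single flow, and every other such flow is supported on one of these dilations. If the shrinker has entropy less than two, this flow is unique up to dilation and has only spherical and cylindrical singularities. As a consequence, a one-sided perturbation of a singularity modeled on such shrinkers has only spherical and cylindrical singularities in a backward parabolic cone.

The proof replaces barriers adapted to the ends by a backward Harnack inequality that holds uniformly about every point.
\end{abstract}

\maketitle

\section{Introduction}

Hypersurfaces $M(t)\subset\RR^{n+1}$, $n\ge2$, move by mean curvature when
\begin{equation}
(\partial_t x)^\perp=\bH_{M(t)}(x).
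\end{equation}
A closed hypersurface can do so smoothly only for a finite time, and its singularities are modeled on self-shrinkers. Huisken conjectured that only round spheres and cylinders occur for generic initial data. The main approach to this conjecture is to push the initial hypersurface slightly to one side. Near a singularity of the original flow, the rescaled perturbed flows converge to an ancient flow lying on one side of the shrinker. This ancient flow records what the singularity turns into.

So far it has been identified only for shrinkers whose ends are known explicitly. When $n\geq3$ there is no such description of the ends in general. We show that none is needed. Informally, our results are as follows; the precise statements are Theorem \ref{theo:main} and Corollary \ref{coro:local}.

\begin{theorem}[One-sided flows, informal]
Let $\Sigma^n\subset\RR^{n+1}$ be a shrinker with bounded curvature. Up to parabolic dilation, there is exactly one maximal ancient flow that emerges from $\Sigma$ to a given side. It is shrinker mean convex.
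\end{theorem}

\begin{theorem}[Perturbed singularities, informal]
If moreover $\Sigma$ has entropy less than $2$, this flow has only multiplicity-one spherical and cylindrical singularities. The same holds, in a backward parabolic cone, for one-sided perturbations of any singularity modeled on such shrinkers.
\end{theorem}

The hypothesis holds for every shrinker that arises at a Type I singularity, and it is preserved under products with $\RR^k$.

\subsection{Previous work on one-sided flows}
Colding--Minicozzi \cite{CM1} showed that spheres and cylinders are the only entropy-stable smooth non-flat shrinkers. Chodosh--Choi--Mantoulidis--Schulze \cite{CCMS1} classified the one-sided flows of compact and of asymptotically conical shrinkers (see also \cite{ChM}). This is a parabolic version of the theorem of Hardt--Simon \cite{HS}. Chodosh--Choi--Schulze \cite{CCS} then allowed cylindrical ends. Together with the multiplicity-one theorem of Bamler--Kleiner \cite{BK}, this settled Huisken's conjecture in $\RR^3$. More recently, Bamler--Lai \cite{BL} classified all ancient flows asymptotic to a round cylinder, and Park \cite{Park} classified the one-sided flows of the area-minimizing quadratic cones. Each of these works uses the explicit shape of the model at infinity.

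\subsubsection{Relationship with the density drop method}
In \cite{CCMS2}, Chodosh--Choi--Mantoulidis--Schulze avoided the classification by proving only that a one-sided perturbation lowers the Gaussian density. Chodosh--Mantoulidis--Schulze \cite{CMS} developed this idea to prove Huisken's conjecture in $\RR^4$ and $\RR^5$ for entropy at most $2$, and in $\RR^6$ for entropy at most that of the circle.

As \cite{CCMS2} points out, this method does not describe the perturbed flow. Its local form \cite[Appendix C]{CCMS2} also requires that no tangent flow split a line. Our results supply the description, and they allow any number of lines.

We stress that we do not prove Huisken's conjecture in any new dimension. Corollary \ref{coro:local} controls a backward parabolic cone rather than a full neighborhood. In particular, it does not prevent a non-generic singularity from reappearing further along the Euclidean factor of the shrinker.

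\subsection{Main results}
A \emph{shrinker} is a smooth properly embedded hypersurface with $\bH+\frac12x^\perp=0$. Write
\[
F(\Sigma)=(4\pi)^{-n/2}\int_\Sigma e^{-|x|^2/4}.
\]
The entropy $\lambda$ is the supremum of $F$ over translates and dilates, and for a flow also over time. A shrinker is connected, it has $\lambda(\Sigma)=F(\Sigma)<\infty$ \cite{CM1,DX}, and its complement has two components. Fix one of them, $\Omega$. Let $\cM_\Sigma$ be the flow $M_t=\sqrt{-t}\,\Sigma$, $t<0$.

We use unit-regular and cyclic integral Brakke flows as in \cite{CCMS1,Wcyc}. The time-$t$ slice of the support of a flow $\cN$ is written $N(t)$, and $\cN^s$ is the image of $\cN$ under $(x,t)\mapsto(sx,s^2t)$. A singular point is \emph{cylindrical} if some tangent flow there is a multiplicity-one shrinking $\SS^k\times\RR^{n-k}$, $1\le k\le n$. All of its tangent flows are then of this form \cite{CIM}.

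\begin{definition}
A \emph{one-sided flow} is a nonzero unit-regular integral Brakke flow $\cN\neq\cM_\Sigma$ on $(-\infty,0)$ with $\lambda(\cN)<2F(\Sigma)$ and $N(t)\subset\sqrt{-t}\,\bar\Omega$ for all $t<0$.
\end{definition}

The entropy bound is needed: a grim reaper has entropy $2$ and lies on one side of a hyperplane.

\begin{theorem}\label{theo:main}
Let $\Sigma^n\subset\RR^{n+1}$ be a shrinker with $\sup_\Sigma|A|<\infty$. There is a cyclic one-sided flow $\cN_\Omega$, of entropy $F(\Sigma)$, with the following properties.
\begin{enumerate}
\item The supports of the flows $\cN_\Omega^s$, $s>0$, partition $\{(x,t):t<0,\ x\in\sqrt{-t}\,\Omega\}$. Moreover, $(x-2t\bH)\cdot\nu\ne0$ at every regular point of $\cN_\Omega$.
\item The support of every one-sided flow is contained in the support of exactly one $\cN_\Omega^s$.
\item Every singular point of $\cN_\Omega$ of density less than $2$ is cylindrical.
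\item If $F(\Sigma)<2$, then all singular points of $\cN_\Omega$ are cylindrical, and every one-sided flow equals some $\cN_\Omega^s$.
\end{enumerate}
\end{theorem}

\begin{corollary}
If $\Omega=\hat\Omega\times\RR^k$, then $\supp\cN_\Omega$ is a parabolic dilation of $\supp\cN_{\hat\Omega}\times\RR^k$.
\end{corollary}
\begin{proof}
The product is a one-sided flow, so its support lies in that of some $\cN_\Omega^s$. The dilations of the two supports partition the same set, so the supports agree.
\end{proof}

\begin{corollary}\label{coro:local}
Let $\cM_j\rightharpoonup\cM$ be unit-regular integral Brakke flows on $[0,\infty)$ with uniformly bounded entropy and $\supp\cM_j\cap\supp\cM=\emptyset$. Let $t_0>0$. Assume that every tangent flow to $\cM$ at $(x_0,t_0)$ is, for negative times, the multiplicity-one flow of a shrinker with bounded curvature and entropy less than $2$. Then for each $L$ there is $r>0$ so that, for $j$ large, all singular points of $\cM_j$ in
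\[
\{(x,t):t_0-r^2<t<t_0,\ |x-x_0|\le L\sqrt{t_0-t}\}
\]
are cylindrical.
\end{corollary}

The tangent flow is not assumed to be unique.

\subsection{Idea of the proof}
We want to show that one-sided flows are totally ordered. The difficulty lies at infinity. The first eigenfunction of $\Sigma$ may decay along some ends and grow along others. So at every time a one-sided flow may be extremely close to $M_t$ in some places, and far away and singular in others.

We therefore work about an arbitrary center. If a one-sided flow comes close to $M_t$ at one point, we show that it is a graph over a very wide backward cone from that point. Its height there is controlled by its infimum near the center (Proposition \ref{prop:harnack}). Wherever the height is small, it is then almost a fixed multiple of a single Jacobi field (Section \ref{sec:amp}). So two flows with different multiples are ordered near $M_t$, and they are a definite distance apart when they leave it. The avoidance principle does the rest.

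Several of the tools are adapted from elsewhere. Playing the growth of a graphical radius against the decay of boundary errors is familiar from \cite{CM2,BL}. The exponential separation of positive solutions is a theme of linear parabolic theory \cite{HPS}, and our Lemma \ref{lemm:contract} follows Hairer--Mattingly's proof of Harris' theorem \cite{HM}. Section \ref{sec:sing} uses the instability of non-cylindrical shrinkers in the manner of \cite{CMS}.

\subsection{Organization}
Section \ref{sec:geom} treats the geometry of $\Sigma$. Section \ref{sec:harnack} proves the backward Harnack inequality and constructs $\cN_\Omega$. Section \ref{sec:amp} orders the one-sided flows, and Section \ref{sec:sing} completes the proofs. Appendix \ref{app} collects the facts that we use about weak set flows.

Throughout, $\Sigma$ has bounded curvature, and $c,C$ denote positive constants that depend only on $\Sigma$ unless indicated otherwise.

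\section{Shrinkers with bounded curvature}\label{sec:geom}

Interior estimates give $|\nabla^kA|\le C_k(-t)^{-(k+1)/2}$ on $M_t$. Let $d(x,t)$ be the signed distance to $M_t$, positive in $\sqrt{-t}\,\Omega$.

\begin{lemma}\label{lemm:barrier}
There is $\delta_0>0$ with the following property. Let $R\ge10n$, $0<\delta\le\delta_0$ and $x_0\in\RR^{n+1}$, and let $Z\subset\{d\ge0\}$ be a weak set flow on $[-1,-\frac14]$. If $d\ge\delta$ on $Z(-1)\cap B_R(x_0)$, then $d\ge\frac23\delta$ on $Z(-\frac14)\cap B_{R/2}(x_0)$.
\end{lemma}
\begin{proof}
Let $\psi=1-R^{-2}|x-x_0|^2-\frac1{10}(t+1)$. It suffices to show that $d-\delta\psi\ge0$ on $Z$. If not, this function has a negative minimum at some $(p,t)\in Z$, where $t>-1$, $p\in B_R(x_0)$ and $0\le d(p,t)<\delta$.

Let $\tilde d$ be the signed distance to the local sheet of the flow $M_t$ through a point nearest to $p$. It is smooth near $(p,t)$, and $\Phi=\tilde d-\delta\psi$ also has a local minimum on $Z$ there. If $\kappa_i$ are the principal curvatures of the sheet, then
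\[
\partial_t\tilde d-\Delta\tilde d=\sum_i\frac{\kappa_i^2\tilde d}{1-\kappa_i\tilde d}\ge0 .
\]
Since $\nabla^2\tilde d(\nabla\tilde d,\cdot)=0$ and $|\nabla\Phi-\nabla\tilde d|\le\delta$, we get
\[
\partial_t\Phi-\tr_{(\nabla\Phi)^\perp}\nabla^2\Phi\ge\tfrac1{10}\delta-2nR^{-2}\delta-C\delta^2>0
\]
for $\delta_0$ small. This contradicts \eqref{eq:touch}.
\end{proof}

\begin{lemma}\label{lemm:reach}
There is $\kappa>0$ so that $M_t$ has an embedded tubular neighborhood of width $\kappa\sqrt{-t}$.
\end{lemma}
\begin{proof}
Choose $c_1>0$ so that points of $\Sigma$ at intrinsic distance between $c_1$ and $2c_1$ are at least $c_1/2$ apart in $\RR^{n+1}$. We may assume that $\delta_0<c_1/4$. For $p\in M_t$, let $e(p,t)$ be the infimum of $|p-q|$ over $q\in M_t$ at intrinsic distance at least $c_1\sqrt{-t}$ from $p$. This function is positive and lower semicontinuous. Where $e<\frac12c_1\sqrt{-t}$, it is touched from above by the distance to another sheet.

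So the proof of Lemma \ref{lemm:barrier} applies with $Z=\supp\cM_\Sigma$ and with $e$ in place of $d$. It shows that
\[
\varsigma(r)=\min\Big\{\delta_0,\ r^{-1}\inf_{M_{-r^2}\cap B_{10nr}(x_0)}e\Big\}
\]
satisfies $\varsigma(r/2)\ge\varsigma(r)$. For $r\ge|x_0|$ we have $\varsigma(r)\ge c$, by self-similarity and the compactness of $\Sigma\cap\bar B_{10n+1}$. Hence $\varsigma(1)\ge c$ for every $x_0$. With the curvature bound, this proves the lemma.
\end{proof}

It follows that any sequence of spatial translates of $\cM_\Sigma$ subconverges smoothly, with multiplicity one, to a possibly empty flow $(M'_t)_{t<0}$ with the same bounds. We call such a flow a \emph{limit translate}.

\begin{lemma}\label{lemm:limit}
Let $M'_t$ be a limit translate. Then each $M'_t$ is connected, and a weak set flow contained in $M'_t$ at one time is contained in it at all later negative times.
\end{lemma}
\begin{proof}
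Two components would be at least $\kappa\sqrt{-t}$ apart at time $t$. By Lemma \ref{lemm:avoid} with $g\equiv1$, their distance is nondecreasing. Letting $t\to-\infty$ gives a contradiction.

For the second claim, fix a compact time interval. If $C'$ is large and $\delta$ is small, the set $\{\dist(\cdot,M'_t)\ge\delta e^{C't}\}$ retreats faster than its mean curvature, so it is a weak set flow. Apply Lemma \ref{lemm:avoid} and let $\delta\to0$.
\end{proof}

Fix a small $\eta_0>0$. A Brakke flow is \emph{graphical} on $B_\rho(x_0)\times I$ if there it is the smooth multiplicity-one normal graph, over all of $M_t$, of a function $u$ with scale-invariant $C^2$ norm at most $\eta_0$. Our radii will have room to spare, so we do not distinguish a ball for the graph from a ball for its domain.

\begin{lemma}\label{lemm:graph}
There are $L,\delta_1>0$ with the following property. Let $\cN$ be a unit-regular integral Brakke flow on $[-16,0)$ with $\lambda(\cN)\le2F(\Sigma)$. If $\cN$ is graphical on $B_{\rho+L}(x_0)\times[-16,-4]$ with $|u|\le\delta_1$, then it is graphical on $B_\rho(x_0)\times[-8,-\frac14]$ with $|u|_{C^3}\le1$.
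\end{lemma}
\begin{proof}
If not, take counterexamples with $L\to\infty$ and $\delta_1\to0$, and translate a point of failure to the spatial origin. A subsequential limit agrees with a limit translate $M'_t$ on $(-16,-4)$. By Lemma \ref{lemm:limit} and the constancy theorem, it is an integer multiple of $M'_t$ at almost every later time.

If it agrees with $M_t'$ before a time $t'<0$, then it has density one at the points of $M'_{t'}$. By unit regularity, the multiplicity remains one slightly beyond $t'$. So the limit is $M'_t$ for all $t\in(-16,0)$. The convergence is then smooth by Brakke's theorem \cite{Brakke,Wreg}, a contradiction.
\end{proof}

The same argument shows that a flow as in Lemma \ref{lemm:graph} which agrees with $\cM_\Sigma$ on an interval agrees with it from then on.

For $t\in[-16,-\frac14]$, with $\partial_t$ taken along normal trajectories, the height of a graphical flow satisfies
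\begin{equation}\label{eq:graph}
|\partial_tu-\Delta u-|A|^2u|\le C(|u|+|\nabla u|+|\nabla^2u|)^2 .
\end{equation}
It also solves a uniformly parabolic homogeneous equation
\begin{equation}\label{eq:linear}
\partial_tu=a^{ij}\nabla_i\nabla_ju+b^i\nabla_iu+b^0u
\end{equation}
with coefficients bounded in terms of $\Sigma$. The \emph{Jacobi equation} $\partial_tw=\Delta w+|A|^2w$ has this form as well.

Since limit translates are connected, points of $\Sigma$ at distance at most $R$ have intrinsic distance at most $C(R)$. So the parabolic Harnack inequality holds uniformly in the center. That is, for each $R$ there is $R'$ so that, if $w\ge0$ solves \eqref{eq:linear} in $B_{R'}(x_0)\times[t',t'']$, then
\begin{equation}\label{eq:harnack}
w(x,\tau)\le C(R)\,w(y,t)\quad\text{for }x,y\in B_R(x_0),\quad t'+\tfrac12\le\tau\le t-\tfrac12,\quad t\le t''.
\end{equation}

\section{A backward Harnack inequality}\label{sec:harnack}

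\begin{lemma}\label{lemm:blowdown}
If $\cN$ is a one-sided flow, then $\cN^s\to\cM_\Sigma$ locally smoothly as $s\to0$. In particular, $\lambda(\cN)=F(\Sigma)$.
\end{lemma}
\begin{proof}
This is as in \cite{CCMS1}. A tangent flow at $-\infty$ comes from a nonzero $F$-stationary integral varifold $V$ supported in $\bar\Omega$. By the strong maximum principle \cite{SW} and the constancy theorem, $V$ is the sum of an integer multiple of $\Sigma$ and an $F$-stationary varifold whose support misses $\Sigma$. The second summand vanishes by the Frankel property \cite[Corollary C.4]{CCMS1}. The entropy bound forces the multiple to be one, and Brakke's theorem applies.
\end{proof}

We now fix a weight. There is $C_1=C_1(\Sigma)$ so that $e^{C_1t}w$ is a supersolution of \eqref{eq:linear} whenever $w>0$ is a function on $\RR^{n+1}$ with $|\nabla w|,|\nabla^2w|\le2nw$. Set $C_2=3e^{8C_1}$, and choose an integer $m\geq1$ with $2^{-m}C_2\le\frac14$. Let
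\[
W(y)=(1+|y|^2/K^2)^{m/2},
\]
where $K$ is so large that both $W$ and $W^2$ are allowed as $w$. Note that $e^{\langle y\rangle}$, with $\langle y\rangle=\sqrt{1+|y|^2}$, is also allowed. Finally, fix $R\ge10n$ so that
\begin{equation}\label{eq:weight}
C_2W(y/2)\le\tfrac12W(y)\qquad\text{for }|y|\ge R .
\end{equation}

A pair $(x_0,r)$ is \emph{admissible} if $\dist(x_0,M_{-r^2})\le2nr$. Given such a pair, put
\[
r_j=2^jr,\qquad t_j=-r_j^2,\qquad W_j(x)=W\big((x-x_0)/r_j\big).
\]
By \eqref{eq:sphere}, the pair $(x_0,r_j)$ is admissible for each $j\ge0$, and $(0,r)$ is always admissible. For a one-sided flow, define
\[
\alpha_j=r_j^{-1}\inf\{d(p,t_j):p\in N(t_j)\cap B_{Rr_j}(x_0)\}.
\]
Lemma \ref{lemm:barrier} gives
\begin{equation}\label{eq:alpha}
\alpha_j\ge\tfrac43\min\{\alpha_{j+1},\delta_0\}.
\end{equation}

\begin{proposition}\label{prop:harnack}
There is $\eps_0>0$ with the following property. Let $\cN$ be a one-sided flow, and let $(x_0,r)$ be an admissible pair with $\alpha_0\le\eps_0$. Then, for all $j\ge0$,
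\[
0<\tfrac43\alpha_{j+1}\le\alpha_j\le C\alpha_{j+1}.
\]
Moreover, with $\rho_j=c\,\alpha_j^{-1/(4m)}$, the flow is graphical on $B_{\rho_jr_j}(x_0)\times[6t_j,\frac14t_j]$, and there
\begin{equation}\label{eq:backward}
u+r_j|\nabla u|+r_j^2|\nabla^2u|\le C\alpha_jr_jW_j .
\end{equation}
In particular, the support of a one-sided flow is disjoint from that of $\cM_\Sigma$.
\end{proposition}
\begin{proof}
If $\eps_0<\delta_0$, then \eqref{eq:alpha} gives $\alpha_{j+1}\le\frac34\alpha_j$ for all $j\ge0$. For $b>0$, put $\rho(b)=b^{-1/(4m)}$. Say that $\cN$ is \emph{$b$-close at level $j$} if it is graphical on $B_{\rho(b)r_j}(x_0)\times[t_{j+1},t_j]$ with $u\le br_jW_j$ there.

Suppose that $\cN$ is $b$-close at level $j+1$, where $b\le b_*$ and $b_*$ is small. Use coordinates $y$ centered at $x_0$ and scaled so that $r_j=1$, and write $\rho=\rho(b)$. On $B_{2\rho}\times[-16,-4]$ we have $u\le2bW(y/2)\le Cb^{3/4}$. By Lemma \ref{lemm:graph}, the flow is graphical on $\bar B_{1.9\rho}\times[-8,-\frac14]$ with $|u|_{C^3}\le1$. There the maximum principle gives
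\[
u\le e^{C_1(t+8)}\big(2bW(y/2)+e^{\langle y\rangle-1.9\rho}\big).
\]
For $b_*$ small we have $e^{1-\rho/10}\le b$, and so
\begin{equation}\label{eq:step}
u\le C_2\,b\,W(y/2)\qquad\text{on }B_{1.8\rho}\times[-8,-\tfrac14].
\end{equation}
By \eqref{eq:weight}, this gives $u\le\frac12bW(y)$ where $|y|\ge R$. If $j\ge1$, then \eqref{eq:harnack} with $t=-\frac14$ gives $u\le C_3\alpha_{j-1}$ on $B_R\times[-4,-1]$. Since $\rho(b/2)\le1.8\rho$, we conclude for $j\ge1$ that
\[
\cN\text{ is }\max\{C_3\alpha_{j-1},\tfrac12b\}\text{-close at level }j .
\]

Take $\eps_0\le b_*/C_3$. By Lemma \ref{lemm:blowdown}, $\cN$ is $b_*$-close at every large level $J$. By downward induction, it is $\max\{C_3\alpha_{j-1},2^{j-J}b_*\}$-close at each level $1\le j\le J$. Now let $J\to\infty$.

If some $\alpha_{j-1}$ vanished, then $\cN$ would agree with $\cM_\Sigma$ for $t\le t_j$, hence for all $t<0$. This is excluded. Thus every $\alpha_j$ is positive, and $\cN$ is $C_3\alpha_j$-close at level $j+1$ for every $j\ge0$. Estimate \eqref{eq:backward} follows from \eqref{eq:step} and Schauder estimates. Using it with index $j+1$ at the time $t_j$ gives $\alpha_j\le C\alpha_{j+1}$.

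Finally, a point $p\in N(t)\cap M_t$ would give $\alpha_0=0$ for the pair $(p,\sqrt{-t})$.
\end{proof}

\begin{proposition}\label{prop:exist}
There is a cyclic one-sided flow $\cN_\Omega$ whose support meets the curve $\{(sx,-s^2):s>0\}$ for every $x\in\Omega$.
\end{proposition}
\begin{proof}
Round off the corners of $\{d(\cdot,-1)\ge1/i\}\cap\bar B_{R_i}$, where $R_i\to\infty$. This gives smooth compact domains $K_i$ exhausting $\Omega$, with $\partial K_i\to\Sigma$ locally smoothly and with uniformly polynomial area growth. Start the level set flow of $K_i$ at time $-1$. By \cite[Appendix B]{HW1} and \cite{Wcyc}, its space-time boundary is the support of a cyclic unit-regular integral Brakke flow $\cN_i$ starting from $\partial K_i$.

By avoidance, the level set flow stays in $\sqrt{-t}\,\Omega$, at a distance from $M_t$ that is bounded below for each $i$. So for $x\in\Omega$ and $i$ large, there is $s_i(x)\in(0,1)$ with $(s_i(x)x,-s_i(x)^2)\in\supp\cN_i$. By Lemma \ref{lemm:limit}, $s_i(x)\to0$.

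Dilate $\cN_i$ by $1/s_i(x)$. Gaussian areas of $\partial K_i$ with centers tending to $0$ and scales tending to $1$ converge to $F(\Sigma)$. So, by Huisken's monotonicity formula, the dilated flows subconverge to an ancient flow of entropy at most $F(\Sigma)$. Its support contains $(x,-1)$, so it is a one-sided flow. Fix $x_*\in\Omega$, pass to such a subsequence, and let $\cN_\Omega$ be the limit for $x=x_*$.

It remains to show that $s_i(x)/s_i(x_*)$ stays bounded away from $0$ and $\infty$ for each $x$. Suppose that it tends to $0$ along a subsequence. Since $\cN_\Omega$ is disjoint from $\cM_\Sigma$, the quantity $\alpha_0$ of $\cN_i$ for the pair $(0,s_i(x_*))$ has a positive lower bound. By \eqref{eq:alpha}, such a bound persists at all smaller dyadic scales. The one-sided flow obtained at the scales $s_i(x)$ then violates Lemma \ref{lemm:blowdown}. The other case is symmetric.
\end{proof}

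\section{The amplitude of a one-sided flow}\label{sec:amp}

Divide the height of $\cN_\Omega^s$ by the number $\alpha_0$ that belongs to this flow and the pair $(0,1)$, and let $s\to0$. By Proposition \ref{prop:harnack} for the pairs $(0,2^{-k})$ and by \eqref{eq:graph}, a subsequence converges locally smoothly to a positive solution $\varphi$ of the Jacobi equation on $\cM_\Sigma$. We fix this $\varphi$.

For any admissible pair, Proposition \ref{prop:harnack} applies to $\cN_\Omega^s$ when $s$ is small. Passing to the limit yields numbers $\beta_j>0$ with
\begin{equation}\label{eq:phi}
\begin{gathered}
\tfrac43\beta_{j+1}\le\beta_j\le C\beta_{j+1},\qquad \varphi(\cdot,t_j)\ge\beta_jr_j\ \text{ in }B_{Rr_j}(x_0),\\
\varphi\le C\beta_jr_jW_j\quad\text{for }t\in[t_{j+1},t_j].
\end{gathered}
\end{equation}

Let $T_j$ be the solution operator of the Jacobi equation from time $t_{j+1}$ to time $t_j$, acting on functions of polynomial growth. It is well defined and order preserving, because $M_t$ has bounded geometry and $e^{C_1t+\langle y\rangle}$ is a supersolution. Put
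\[
P_jf=\frac{T_j(\varphi f)}{\varphi},\qquad V_j=\frac{\beta_jr_jW_j^2}{\varphi(\cdot,t_j)} .
\]
Then $P_j1=1$. By \eqref{eq:phi}, we have $V_j\ge cW_j$ everywhere and $V_j\le C$ in $B_{Rr_j}(x_0)$. Also $T_j(W_{j+1}^2)\le e^{3C_1}W_{j+1}^2$, and by \eqref{eq:weight} this is at most $\frac14W_j^2$ outside $B_{Rr_j}(x_0)$. Hence
\begin{equation}\label{eq:lyapunov}
P_jV_{j+1}\le\tfrac12V_j+C_4 .
\end{equation}

\begin{lemma}\label{lemm:contract}
There are $\sigma>0$ and $\vartheta<1$, depending only on $\Sigma$, so that the seminorms
\[
[f]_j=\sup_{x,y\in M_{t_j}}\frac{|f(x)-f(y)|}{2+\sigma V_j(x)+\sigma V_j(y)}
\]
satisfy $[P_jf]_j\le\vartheta[f]_{j+1}$.
\end{lemma}
\begin{proof}
Fix $z\in M_{2t_j}\cap B_{Rr_j}(x_0)$. Solve the Jacobi equation with data $\varphi f$ at time $t_{j+1}$, and let $\pi(f)$ be the value of the solution at $(z,2t_j)$ divided by $\varphi(z,2t_j)$. Then $\pi$ is a positive linear functional with $\pi(1)=1$. The set $\{V_j\le8C_4\}$ lies in $B_{Cr_j}(x_0)$. So \eqref{eq:harnack} and \eqref{eq:phi} give $c_2\in(0,1)$ with $P_jf\ge c_2\pi(f)$ on this set for all $f\ge0$. Let $\sigma=c_2/(6C_4)$.

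Suppose that $[f]_{j+1}\le1$. After subtracting the constant $\inf(f+1+\sigma V_{j+1})$, we have $|f|\le1+\sigma V_{j+1}$. Given $x,y$, write $v=V_j(x)+V_j(y)$. If $v\ge8C_4$, then \eqref{eq:lyapunov} gives
\[
|P_jf(x)-P_jf(y)|\le2+\tfrac34\sigma v\le\frac{2+6\sigma C_4}{2+8\sigma C_4}\,(2+\sigma v).
\]
If $v<8C_4$, then $P_j-c_2\pi$ is a positive functional of mass $1-c_2$ at both points. So
\[
|P_j f(x)-P_jf(y)|\le2(1-c_2)+6\sigma C_4=2-c_2 .\qedhere
\]
\end{proof}

\begin{proposition}\label{prop:amp}
Each one-sided flow has an \emph{amplitude} $a(\cN)\in(0,\infty)$ such that, for every $L$, we have $u/\varphi\to a(\cN)$ uniformly on $M_t\cap B_{L\sqrt{-t}}$ as $t\to-\infty$.

Moreover, for $\eta>0$ there is $\eps=\eps(\Sigma,\eta)>0$ with the following property. If $x\in M_t$ and
\[
\min\{\dist(x,N(t)),\ a(\cN)\varphi(x,t)\}\le\eps\sqrt{-t},
\]
then $N(t)$ is graphical in $B_{R\sqrt{-t}}(x)$, and
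\[
|u(x,t)-a(\cN)\varphi(x,t)|\le\eta\,a(\cN)\varphi(x,t).
\]
\end{proposition}
\begin{proof}
Take an admissible pair with $\alpha_0\le\eps_1$, where $\eps_1\le\eps_0$ will be chosen small. Let $\chi_j$ be a standard cutoff for $B_{\rho_jr_j}(x_0)$, equal to $1$ on the ball of half the radius. Set
\[
f_j=(\chi_ju/\varphi)(\cdot,t_j),\qquad A_j=\alpha_j/\beta_j .
\]
Consecutive $A_j$ are comparable, and $0\le f_j\le CA_jV_j$.

Scale so that $r_j=1$. By \eqref{eq:graph} and \eqref{eq:backward}, the function $\chi_ju$ solves the Jacobi equation on $[t_{j+1},t_j]$ up to an error of size
\[
C\alpha_j^2W_j^2+C\alpha_jW_j\mathbf 1_{\{|x-x_0|\ge\rho_j/2\}}\le C\alpha_j^{5/4}W_j^2 .
\]
Here we used that $W_j\ge c\alpha_j^{-1/4}$ where $|x-x_0|\ge c\rho_j$. The same bound holds for $(\chi_j-\chi_{j+1})u$ at time $t_{j+1}$. So the maximum principle gives
\begin{equation}\label{eq:error}
|f_j-P_jf_{j+1}|\le C\alpha_j^{1/4}A_jV_j .
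\end{equation}

We first show that $[f_j]_j/A_j$ is small. Choose $z_j\in M_{t_j}\cap B_{Rr_j/2}(x_0)$, and put $q_j=f_j(z_j)$. This number is comparable to $A_j$. Fix $k$, and let $P=P_j\cdots P_{j+k-1}$. By \eqref{eq:error} and \eqref{eq:lyapunov},
\[
|f_j-Pf_{j+k}|\le C(k)\alpha_j^{1/4}A_jV_j,\qquad PV_{j+k}(z_j)\le C_5,
\]
with $C_5$ independent of $k$. So the probability measure $f\mapsto Pf(z_j)$ gives mass at least $\frac12$ to $\{V_{j+k}\le2C_5\}$. On this set $f_{j+k}\ge cA_{j+k}$, by \eqref{eq:harnack} and \eqref{eq:phi}. If $\eps_1$ is small in terms of $k$, it follows that $A_{j+k}\le CA_j$, with $C$ independent of $k$. Lemma \ref{lemm:contract} now gives
\[
e_j:=[f_j]_j/q_j\le C\vartheta^k+C(k)\eps_1^{1/4}.
\]
Choosing $k$ and then $\eps_1$, we can make $\sup_je_j$ as small as we like.

Next, $|f_{j+1}-q_{j+1}|\le Ce_{j+1}q_{j+1}V_{j+1}$. So \eqref{eq:error} and Lemma \ref{lemm:contract} give
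\[
\Big|\frac{q_j}{q_{j+1}}-1\Big|\le C(e_{j+1}+\alpha_j^{1/4}),\qquad
e_j\le\vartheta\,\frac{q_{j+1}}{q_j}\,e_{j+1}+C\alpha_j^{1/4}.
\]
We may assume that $\vartheta q_{j+1}/q_j\le\frac12(1+\vartheta)$. Iterating the second inequality gives $e_j\le C\alpha_j^{1/4}$. Since the $\alpha_j$ decay geometrically, $q_j$ converges to some $a\in(0,\infty)$, and
\begin{equation}\label{eq:ratio}
|f_j-a|\le C\alpha_j^{1/4}aV_j .
\end{equation}
Applying the maximum principle on each $[t_{j+1},t_j]$, and bounding $\varphi$ from below by \eqref{eq:harnack}, we find that $u/\varphi\to a$ uniformly on $M_t\cap B_{L\sqrt{-t}}$. In particular, $a$ does not depend on the pair. Pairs with $\alpha_0\le\eps_1$ exist by Lemma \ref{lemm:blowdown}, so the first assertion is proved.

For the second, use the pair $(x,\sqrt{-t})$. By \eqref{eq:ratio}, it suffices to show that $\alpha_0\le C\eps$. This is clear if $\dist(x,N(t))\le\eps\sqrt{-t}$. Otherwise $a\beta_0\le\eps$. Let $J\geq0$ be the least index with $\alpha_J\le\eps_1$. Applying \eqref{eq:ratio} to the pair $(x,r_J)$ gives $\alpha_J\le Ca\beta_J\le C\eps$. If $J\ge1$, then \eqref{eq:backward} at the time $\frac14t_J$ gives $\alpha_{J-1}\le C\eps\le\eps_1$, a contradiction. So $J=0$.
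\end{proof}

\begin{lemma}\label{lemm:scale}
There is $\gamma>0$ so that $a(\cN^s)=s^\gamma a(\cN)$ for every one-sided flow $\cN$.
\end{lemma}
\begin{proof}
The height of $\cN^s$ is $s\,u(x/s,t/s^2)$. So for $x\in\Sigma\cap B_R$,
\[
\frac{a(\cN^s)}{a(\cN)}=\lim_{r\to\infty}\frac{s\,\varphi(rx/s,-r^2/s^2)}{\varphi(rx,-r^2)} .
\]
The right side is measurable in $s$ and independent of $\cN$, hence multiplicative in $s$. So it equals $s^\gamma$ for some $\gamma$. By \eqref{eq:phi}, it is at least $c(4/3)^k$ when $s=2^k$. Thus $\gamma>0$.
\end{proof}

\begin{proposition}\label{prop:order}
One-sided flows with different amplitudes have disjoint supports.
\end{proposition}
\begin{proof}
Suppose that $a(\cN_1)<a(\cN_2)$. We claim that there are $\eps,\eta>0$ so that
\begin{equation}\label{eq:near}
\dist(p,N_1(t))\ge\eta\,d(p,t)>0\quad\text{if }p\in N_2(t)\text{ and }d(p,t)\le2\eps\sqrt{-t}.
\end{equation}
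Indeed, let $x\in M_t$ be the point nearest to $p$. Proposition \ref{prop:amp} for $\cN_2$ shows that $d(p,t)=u_2(x,t)$ is close in ratio to $a(\cN_2)\varphi(x,t)$. Hence $a(\cN_1)\varphi(x,t)\le4\eps\sqrt{-t}$, and the proposition applies to $\cN_1$ as well. So $N_1(t)$ is a graph with small gradient near $x$, and $u_1(x,t)\le(1-2\eta)u_2(x,t)$ for suitable $\eta$ and $\eps$. This gives \eqref{eq:near}.

Put $\theta=\eta\eps/2$. Call $(p,t)\in\supp\cN_2$ \emph{bad} if
\[
d(p,t)\ge\eps\sqrt{-t}\qquad\text{and}\qquad\dist(p,N_1(t))<\tfrac12\theta\sqrt{-t}.
\]
By \eqref{eq:near}, it suffices to show that there are no bad points.

We claim that there is $L$ so that, whenever $(p,t)$ is bad, there is a bad point $(p',4t)$ with $|p'-p|\le L\sqrt{-t}$. If not, take counterexamples with $L\to\infty$. Dilate so that $t=-1$, and translate $p$ to $0$. Along a subsequence, the supports of $\cN_2$ and $\cN_1$ on $[-4,-1]$ converge to weak set flows $Z$ and $Z'$. The functions $\min\{d-\eps\sqrt{-t},1\}$ converge to a Lipschitz function $g$.

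By \eqref{eq:near}, the points of $Z(t)$ with $|g|<\eps/2$ are at distance at least $\theta$ from $Z'(t)$. So are the points of $Z(-4)$ with $g>-\eps/2$, because the bad points at that time have gone to infinity. Lemma \ref{lemm:avoid} gives $\dist(0,Z'(-1))\ge\theta$. But this distance is at most $\theta/2$, and the claim follows.

Iterating the claim from one bad point $(p,t)$ gives bad points $(p_k,4^kt)$ with $|p_k|\le|p|+2^kL\sqrt{-t}$. They lie in $\supp\cN_2$ and satisfy $d(p_k,4^kt)\ge2^k\eps\sqrt{-t}$. This contradicts Lemma \ref{lemm:blowdown}.
\end{proof}

\section{Proof of Theorem \ref{theo:main} and Corollary \ref{coro:local}}\label{sec:sing}

\begin{proof}[Proof of Theorem \ref{theo:main} (1) and (2)]
The supports of the flows $\cN_\Omega^s$ lie in the stated set by Proposition \ref{prop:harnack}, and they cover it by Proposition \ref{prop:exist}. By Lemma \ref{lemm:scale}, their amplitudes take each positive value exactly once. So they are pairwise disjoint by Proposition \ref{prop:order}. The same proposition shows that a one-sided flow can meet only the $\cN_\Omega^s$ of its own amplitude. This proves (2).

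Near a regular point of $\cN_\Omega$, the function
\[
G=(x-2t\bH)\cdot\nu
\]
is the normal velocity of $s\mapsto\cN_\Omega^s$ at $s=1$. It therefore solves the Jacobi equation. It does not change sign locally, since the flows are disjoint. If it vanished at a point, it would vanish on a backward neighborhood by the strong maximum principle. The flow would then be locally invariant under dilations there, contradicting disjointness.
\end{proof}

For (3) we use the following form of the instability theorem. It is due to Colding--Minicozzi \cite{CM1} in the smooth case and to Zhu \cite{Zhu} in the singular case; see also \cite{CMS}. Let $\mathsf L=\Delta-\frac12x\cdot\nabla+|A|^2+\frac12$.

\begin{theorem}[\cite{CM1,Zhu,CMS}]\label{theo:unstable}
Let $V\neq0$ be a cyclic $F$-stationary integral $n$-varifold in $\RR^{n+1}$ with $F(V)<2$. Then $\reg V$ is nonempty, connected and of multiplicity one. Unless $V$ is a hyperplane, a round sphere or a round cylinder, every sufficiently large smooth compact connected domain in $\reg V$ has a positive Dirichlet eigenfunction $\mathsf L\psi=\mu\psi$ with $\mu>1$.
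\end{theorem}

\begin{proof}[Proof of Theorem \ref{theo:main} (3)]
Suppose that $(x_0,t_0)$, $t_0<0$, is a non-cylindrical singular point of $\cN_\Omega$ with density less than $2$. Then no tangent flow there is a hyperplane, a sphere or a cylinder. We will show that $G$ grows faster than its definition allows.

Let $\cG(r)$ be the set of $x\in N_\Omega(t_0-r^2)\cap B_{Lr}(x_0)$ such that the flow is regular, with $|A|\le L/r$, in the space-time parabolic ball of radius $r/L$ about $(x,t_0-r^2)$. The set of tangent flows is compact, and each has regular points. So we can fix $L$ so that $\cG(r)\ne\emptyset$ for all small $r$. Put
\[
h(r)=r\inf_{\cG(r)}|G(\cdot,t_0-r^2)| .
\]
By (1), $h(r)>0$. Since $|\bH|\le nL/r$ on $\cG(r)$, the function $h$ is bounded as $r\to0$. So there are $r_i\to0$ with
\begin{equation}\label{eq:nogrowth}
h(\theta r_i)\le2h(r_i)\qquad\text{for all }\theta\in(0,1).
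\end{equation}

Let $V$ be the $F$-stationary varifold of a tangent flow along a subsequence of the $r_i$. Use the variables $y=(x-x_0)/r$ and $\tau=2\log(r_i/r)$, where $r=\sqrt{t_0-t}$. In these variables the flows converge smoothly to the static $\reg V$ on compact subsets. For each fixed $\theta$, the rescaled sets $\cG(\theta r_i)$ accumulate in a compact subset of $\reg V$ that does not depend on $\theta$. Choose a domain $D$ that contains this subset in its interior, with $\psi$ and $\mu>1$ as in Theorem \ref{theo:unstable}.

The positive functions
\[
w_i=\frac{r_i^2\,|G|}{r\,h(r_i)}
\]
solve linear equations near $D$ that converge smoothly to $\partial_\tau w=\mathsf Lw$. At $\tau=0$, each of them is at least $1$ somewhere in $D$. By the Harnack inequality, $w_i\ge c'\psi$ on $D$ at $\tau=1$, for some $c'>0$. Compare $w_i$ with the solution of the corresponding Dirichlet problem on $D$. This gives
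\[
\liminf_{i\to\infty}w_i\ge c'e^{\mu(\tau-1)}\psi
\]
locally uniformly for $\tau\ge1$. Since $r|G|=e^{-\tau}h(r_i)w_i$, it follows that
\[
\liminf_{i\to\infty}\frac{h(\theta r_i)}{h(r_i)}\ge c''\theta^{-2(\mu-1)}
\]
for small $\theta$, with $c''>0$ independent of $\theta$. This contradicts \eqref{eq:nogrowth}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:main} (4)]
All densities of $\cN_\Omega$ are at most $F(\Sigma)<2$, so (3) applies at every singular point. By White's stratification theorem \cite{Wstrat}, the set $S=\sing\cN_\Omega$ has parabolic Hausdorff dimension at most $n-1$.

Let $\cN$ be a one-sided flow. After a dilation, $\supp\cN\subset\supp\cN_\Omega$. At a point of $\supp\cN\setminus S$, the density of $\cN$ is a positive integer less than $2$. By unit regularity, $\cN=\cN_\Omega$ near that point. So
\[
\mathcal D=\reg\cN_\Omega\setminus\supp\cN
\]
is a smooth properly embedded flow in the complement of $S$.

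Huisken's monotonicity formula holds for $\mathcal D$. To see this, cover $S$ by a locally finite family of parabolic balls with $\sum r_i^n$ arbitrarily small. Take standard cutoffs $\chi_i$ that equal $1$ on these balls, and put $\zeta=\max\{0,1-\sum\chi_i\}$. Then, weakly on $\mathcal D$,
\[
(\partial_t-\Delta)\zeta\le C\sum r_i^{-2}\mathbf 1_{\supp\chi_i}.
\]
So the error in the monotonicity formula weighted by $\zeta$ is at most a fixed multiple of $\sum r_i^n$.

If $\mathcal D$ were nonempty, its Gaussian ratios about one of its points would be at least $1$ at every scale. Letting the scale tend to infinity, Lemma \ref{lemm:blowdown} would give $F(\Sigma)\ge F(\Sigma)+1$. So $\cN=\cN_\Omega$ away from $S$. Both flows have bounded area ratios, and the slices of $S$ are $\mathcal H^n$-null. Hence $\cN=\cN_\Omega$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{coro:local}]
If the claim fails, then along a subsequence there are non-cylindrical singular points $(x_j,t_j)\to(x_0,t_0)$ of $\cM_j$ with $t_j<t_0$ and $|x_j-x_0|\le L\sqrt{t_0-t_j}$. Translate $(x_0,t_0)$ to the origin and dilate by $(t_0-t_j)^{-1/2}$. Along a further subsequence, for negative times, $\cM$ converges smoothly to some $\cM_\Sigma$ and $\cM_j$ converges to a flow $\cN$. The points converge to some $Y\in\supp\cN$ at time $-1$. Monotonicity gives $\lambda(\cN)\le F(\Sigma)<2$.

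Since $\cM_j$ is disjoint from $\cM$, it splits on compact sets into two Brakke flows, one on each side of $\cM$. So $\cN=\cN_++\cN_-$, where the summands are unit-regular and supported on the two closed sides of $\cM_\Sigma$. By Lemma \ref{lemm:blowdown}, each nonzero summand has tangent flow $\cM_\Sigma$ at $-\infty$. So only one summand is nonzero.

By Theorem \ref{theo:main}, $Y$ is either a regular point or a cylindrical singular point of $\cN$. In the first case, $(x_j,t_j)$ is regular for large $j$ by Brakke's theorem. In the second case we use the uniform mean convex neighborhood theorem of Bamler--Lai \cite{BL}. It implies that, for convergent unit-regular integral Brakke flows, singular points tending to a cylindrical point of the limit are eventually cylindrical. Either case is a contradiction.
\end{proof}

\appendix

\section{Avoidance for weak set flows}\label{app}

A \emph{weak set flow} is a closed subset of space-time that satisfies the avoidance principle against smooth compact mean curvature flows. We recall some standard facts from \cite{Ilm,HW2}. Supports of integral Brakke flows are weak set flows, and the class is closed under local Hausdorff limits. Comparison with spheres gives
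\begin{equation}\label{eq:sphere}
\dist(p,Z(\tau))\le\sqrt{2n(t-\tau)}\qquad\text{for }p\in Z(t),\ \tau<t .
\end{equation}
In particular, lower bounds for the distance between slices pass to space-time Hausdorff limits. If $\Phi$ is smooth and $\Phi|_Z$ has a local minimum after the initial time, at a point where $\nabla\Phi\ne0$, then at that point
\begin{equation}\label{eq:touch}
\partial_t\Phi-\tr_{(\nabla\Phi)^\perp}\nabla^2\Phi\le0 .
\end{equation}
Finally, we use Ilmanen's localized avoidance principle \cite[Appendix C]{CCMS1}: two weak set flows that are disjoint in $B_r(p)\times(t-r^2,t)$ cannot both contain $(p,t)$.

The next lemma is a version with boundary of the avoidance principle for noncompact flows \cite{Wavoid}.

\begin{lemma}\label{lemm:avoid}
Let $Z,Z'$ be weak set flows on $[t',t'']$, let $g$ be a Lipschitz function on $\RR^{n+1}\times[t',t'']$, and let $\eps,\theta>0$. Suppose that $\dist(p,Z'(t))\ge\theta$ for all $p\in Z(t)$ such that
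\[
|g(p,t)|<\eps,\qquad\text{or}\qquad t=t'\ \text{ and }\ g(p,t)>-\eps .
\]
Then $\dist(p,Z'(t))\ge\theta$ for all $p\in Z(t)$ with $g(p,t)\ge0$.
\end{lemma}
\begin{proof}
Let $D(t)$ be the infimum of $\dist(p,Z'(t))$ over $p\in Z(t)$ with $g(p,t)\ge0$. By \eqref{eq:sphere},
\[
D(t)\ge\min\{\theta,D(\tau)\}-2\sqrt{2n(t-\tau)}
\]
whenever $t-\tau>0$ is small. Put $\ell(t)=\theta-\delta(1+t-t')$, where $\delta>0$ is so small that $\ell>0$. It suffices to show that $D\ge\ell$.

If not, then $t_*=\inf\{t:D(t)<\ell(t)\}$ is larger than $t'$. Choose $t_i\to t_*$, $p_i\in Z(t_i)$ and $q_i\in Z'(t_i)$ with $g(p_i,t_i)\ge0$ and $|p_i-q_i|<\ell(t_i)$. The hypothesis forces $g(p_i,t_i)\ge\eps$. Translate by $-p_i$ and pass to limits $Z_\infty\ni(0,t_*)$ and $Z'_\infty\ni(v,t_*)$, where $|v|\le\ell(t_*)$.

For $t<t_*$ close to $t_*$, the points of $Z_\infty(t)$ near $0$ are at distance at least $\ell(t)>|v|$ from $Z'_\infty(t)$. So $Z_\infty$ and $Z'_\infty-v$ are disjoint in a backward neighborhood of $(0,t_*)$, and both contain this point. This contradicts the localized avoidance principle.
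\end{proof}

\end{document}
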